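\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The optimal area condition]{The optimal area condition in the prescribed mean curvature Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10; Secondary 49Q05, 49Q20, 35J93}

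\begin{abstract}
In this paper we determine the optimal constant in the area condition of Wente and Steffen for the prescribed mean curvature (PMC) Plateau problem in $\R^3$. Steffen proved in 1976 that an oriented Jordan curve $\Gamma$ with least spanning area $A_\Gamma$ bounds a disk of mean curvature $H$ whenever $A_\Gamma\sup H^2<2\pi/3$, while the round circle suggests the threshold $\pi$. We show that $2\pi/3$ is sharp. We construct smooth oriented curves with $A_\Gamma$ arbitrarily close to $2\pi/3$, and smooth functions $0\leq H\leq 1$, for which there is no solution of any genus, even with self-intersections and branch points. The same oriented curves bound no embedded surface of constant mean curvature $1$.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we study the prescribed mean curvature (PMC) Plateau problem in $\R^3$. Let $\Gamma$ be a smooth oriented Jordan curve and let $H:\R^3\to\R$ be smooth and bounded. An \emph{$H$-surface spanning $\Gamma$} is a map $X\in C^0(\overline{\cM})\cap C^2(\cM)\cap W^{1,2}(\cM)$, defined on a compact connected Riemann surface with one boundary component, which satisfies
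\begin{equation}\label{eq:H}
\Delta X=2H(X)X_u\wedge X_v,\qquad |X_u|^2-|X_v|^2=X_u\cdot X_v=0
\end{equation}
in conformal coordinates and maps $\pa\cM$ monotonically onto $\Gamma$, preserving the orientation. The classical problem asks for a solution with $\cM$ a disk.

Our motivation is the search for the exact geometric conditions under which this problem is solvable. One group of known conditions places $\Gamma$ inside a barrier. Hildebrandt \cite{Hil70} solved the problem for constant $|H|\leq 1/R$ when $\Gamma$ lies in a ball of radius $R$. This is optimal because, by the flux argument of Heinz \cite{Hei69}, a circle of radius $R$ bounds no surface of constant mean curvature $H>1/R$. Gulliver--Spruck \cite{GS72} treated general barriers. More recently Zhou \cite{Zhou22} studied compact $3$-manifolds with sufficiently mean convex boundary under the Nc-f assumption, which excludes subdomains whose whole boundary has the prescribed mean curvature.

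A second kind of condition uses only the infimum $A_\Gamma$ of the areas of disks spanning $\Gamma$:
\begin{equation}\label{eq:area}
\sup|H|<c\,\sqrt{\pi/A_\Gamma}.
\end{equation}
For constant $H$, Wente \cite{Wen69} proved existence with $c=1/5$, and Steffen \cite{Ste72} with $c=0.52$. In \cite{Ste76a,Ste76b} Steffen proved that \emph{for variable $H$, condition \eqref{eq:area} with $c=\sqrt{2/3}$ implies the existence of a disk-type $H$-surface spanning $\Gamma$}. We refer to \cite{Str88,BCG02,DHT10} for accounts of this theory, and to \cite{DS99,DSc15} for Riemannian and parabolic versions. Heinz's circle shows that $c$ cannot exceed $1$, and $c=1$ is the natural conjecture; compare \cite[Problem 4.1]{Lop25} for the analogous question about graphs. To our knowledge neither end of the interval $[\sqrt{2/3},1]$ has been improved since 1976.

Our main result says that the circle is not extremal and that Steffen's constant is the right one.

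\begin{theorem}\label{thm:A}
For every $\eps>0$ there are a smooth oriented Jordan curve $\Gamma$ with $A_\Gamma<\frac{2\pi}{3}+\eps$ and a smooth function $H:\R^3\to[0,1]$ such that no $H$-surface of any genus spans $\Gamma$. Consequently the optimal constant in \eqref{eq:area} is $c=\sqrt{2/3}$.
\end{theorem}

\begin{theorem}\label{thm:B}
For the curve $\Gamma$ of Theorem \ref{thm:A} and any constant $H\geq1$, no embedded $H$-surface of any genus spans $\Gamma$.
\end{theorem}

Some comments on these statements are in order. Theorem \ref{thm:A} assumes nothing about area, stability, self-intersections or branch points. The curve lies on the boundary of a convex domain. The proof also shows that there is no closed surface of mean curvature $\pm H$, so every bounded domain has the Nc-f property of \cite{Zhou22} with $f=2H$. As in Steffen's theorem, the orientation of $\Gamma$ is part of the data, and we make no claim about the opposite orientation. For constant $H$ we exclude only embedded solutions; whether self-intersecting ones always exist up to $c=1$ is not decided here.

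The following heuristic explains where $2\pi/3$ comes from. Let $\Gamma$ be the outline of a fine comb drawn on the lower unit hemisphere. Its teeth run along meridians and occupy a fraction $\theta(\beta)$ of the parallel at distance $\beta$ from the south pole. When the edge of a film advances along the comb, the film leaves the teeth and covers the gaps between them. So it behaves like a capillary surface whose contact angle has cosine $2\theta-1$, as in the wetting of heterogeneous surfaces \cite{AD05,CM07}. The second unit sphere through the parallel $\beta$ meets the hemisphere at the angle $2\beta$. Hence for $\theta=\cos^2\beta$ a film of mean curvature $1$ slides freely up to the equator, and beyond the equator nothing holds it. The area of this comb is
\begin{equation}\label{eq:twothirds}
\int_0^{\pi/2}2\pi\sin\beta\cos^2\beta\,d\beta=\frac{2\pi}{3}.
\end{equation}

The proof has two steps.
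\begin{enumerate}
\item For a comb with finitely many teeth we foliate an unbounded region by surfaces with boundary $\Gamma$ and mean curvature in $[0,1)$. The leaves minimize auxiliary functionals. The main point is their uniqueness, which we deduce from a flux identity for a conformal vector field. Theorem \ref{thm:B} follows by sweeping.
\item Let $H_*$ be the mean curvature of the leaves. The only solutions for $H_*$, even in the varifold sense, are the leaves. We then raise $H_*$ so slightly that every solution must still be embedded, while the sweeping argument excludes all embedded ones.
\end{enumerate}
For the ball, the conformal field in (1) was used in capillarity by Wang--Xia \cite{WX19}. In (2) the absence of closed solutions gives area bounds. This principle is due to White \cite{Wh09b}, and it parallels the role of the Nc-f property in \cite{Zhou22}.

The plan of the paper is the following. Section 2 recalls facts on varifolds. In section 3 we define the curve and the variational problem. In section 4 we prove a flatness estimate near the comb. In section 5 we construct the foliation. In section 6 we prove Theorems \ref{thm:A} and \ref{thm:B}.

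\section{Preliminary}
We write $x=(x_1,x_2,z)$ and use cylindrical coordinates $(r,\varphi,z)$. The symbol $|\cdot|$ denotes the area of a surface or the volume of a set. The mean curvature with respect to a unit normal $\nu$ is $\frac12\dv\nu$. Thus a solution of \eqref{eq:H} has mean curvature $H$ with respect to $\nu=-X_u\wedge X_v/|X_u\wedge X_v|$. An embedded surface is identified with its multiplicity one varifold. For sets of finite perimeter and almost minimizing boundaries we refer to \cite{Mag12}.

\begin{Def}
Let $G\geq0$ be bounded and upper semicontinuous, and let $V\neq0$ be a $2$-varifold with compact support in $\R^3$. We call $V$ a \emph{closed $G$-varifold} if $|\delta V(Z)|\leq2\int G|Z|\,d\|V\|$ for all $C^1$ vector fields $Z$. We call $V$ a \emph{spanning $G$-varifold} if it is integral, its flat chain mod $2$ has boundary $\Gamma$, and
\[
|\delta V(Z)|\leq 2\int G|Z|\,d\|V\|+\int_\Gamma|Z|\qquad\text{for all }Z.
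\]
A \emph{$G$-varifold} is a varifold of either kind.
\end{Def}

An $H$-surface $X$ spanning $\Gamma$ is $C^1$ up to the boundary \cite[Chapter 2]{DHT10}. Its image, counted with multiplicity, is a spanning $|H|$-varifold. Indeed, one integrates $\int\nabla X\cdot\nabla(Z\circ X)$ by parts and uses that the normal and tangential derivatives of $X$ on $\pa\cM$ have the same length.

We use the following known results.

\smallskip
\noindent\textbf{(V1) Compactness} \cite{All72,Wh09a}. A sequence of spanning $G$-varifolds with bounded masses and supports subconverges to a spanning $G$-varifold.

\smallskip
\noindent\textbf{(V2) Regularity} \cite{All72,All75}. Consider integral varifolds with bounded mean curvature away from a smooth curve contained in their support. Near a point of the curve with density $\frac12$, such a varifold is an embedded $C^{1,1/2}$ surface with boundary. Suppose a sequence of them, with uniform bounds for the mean curvature and for the curvature and reach of the curves, converges to an embedded $C^1$ surface of multiplicity one bounded by the limit curve. Then on compact sets they are eventually embedded $C^{1,1/2}$ surfaces with boundary, and they converge in $C^1$.

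\smallskip
\noindent\textbf{(V3) Maximum principle} \cite{SW89,Wh10}. Let $V$ be a $G$-varifold and $x\in\spt V$, with $x\notin\Gamma$ if $V$ is spanning. Suppose that near $x$ we have $\spt V\subset\overline U$, where $U$ is a $C^2$ domain with $x\in\pa U$ and outward mean curvature $H_{\pa U}$. Then $H_{\pa U}(x)\leq G(x)$. If moreover there is a Lipschitz function $g$ near $x$ with $G\leq g$ on $\spt V$ and $g\leq H_{\pa U}$ on $\pa U$, then $\spt V$ contains a neighborhood of $x$ in $\pa U$. (The second statement follows from the first by perturbing $\pa U$ with Hopf's comparison function.)

\smallskip
\noindent\textbf{(V4) Locality} \cite{Sch09}. The mean curvature vectors of an integral varifold with bounded mean curvature and of a $C^2$ surface contained in its support agree almost everywhere on that surface.

\smallskip
The parity argument in the next lemma is taken from White \cite{Wh21}.

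\begin{lem}\label{lm:wedge}
Suppose a spanning $G$-varifold $V$ is supported in a set whose tangent cone at each point of $\Gamma$ is a wedge of angle less than $\pi$, with edge tangent to $\Gamma$. Then near $\Gamma$, $V$ is an embedded $C^{1,1/2}$ surface with boundary $\Gamma$.
\end{lem}
\begin{proof}
By \cite[Section 5]{All75} a tangent cone at a point of $\Gamma$ is a finite sum of half-planes in the wedge. Their number is odd, say $2m+1$, because the boundary mod $2$ passes to the limit \cite{Wh09a}. Their conormals $\eta_1,\dots,\eta_{2m+1}$, ordered by angle, satisfy $|\sum\eta_i|\leq1$ by the first variation inequality. But $(\eta_i+\eta_{i+m+1})\cdot\eta_{m+1}>0$ for $1\leq i\leq m$. Thus $m=0$ and (V2) applies.
\end{proof}

\section{The curve and the variational problem}
In this section we define $\Gamma$ and record the basic properties of minimizing surfaces spanning it.

\subsection{The curve}
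Fix $b\in(0,10^{-2})$. Let $\Omega$ be the set of points at distance less than $1$ from $\{r\leq b,\ z\geq0\}$. It is convex. Its $C^{1,1}$ boundary consists of the flat disk $\{r\leq b,\ z=-1\}$, the toroidal part
\[
(r,z)=(b+\sin\beta,\,-\cos\beta),\qquad 0\leq\beta\leq\pi/2,
\]
and the half-cylinder $\{r=1+b,\ z\geq0\}$. The last two parts have mean curvature greater than $1/3$. Let $\gamma$ be the outward normal and $d=\dist(\cdot,\pa\Omega)$. On the toroidal part $x=b\,\pa_r+\gamma$. Since $d$ is concave in $\Omega$ and $d(0)=1$,
\begin{equation}\label{eq:xd}
x\cdot\nabla d\leq d-1 .
\end{equation}

Consider the conformal vector field
\[
Y=\tfrac12(1-b^2+|x|^2)\,e_3-z\,x .
\]
Its divergence along every plane is $-2z$. It multiplies the function $(r-b)^2+z^2-1$ by $-z$. Hence $|Yd|\leq d$ near the toroidal part, and on that part $Y=r\,\pa_\beta$.

For $k>0$ let $\xi_k=(kx_1,kx_2,\sqrt{1-k^2r^2})$ on $\{r\leq1/k\}$. This is the unit normal of the upper hemispheres of radius $1/k$ centered on the axis, and $\dv\xi_k=2k$. Put $k_1=1/(1+2b)$ and $k_2=1/(1+b)$. For $k\leq k_2$ we have on the toroidal part
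\begin{equation}\label{eq:angle}
\xi_k\cdot\gamma=-\cos\Theta(k,\beta),\quad \xi_k\cdot Y=r\sin\Theta(k,\beta),\quad
\Theta(k,\beta):=\beta+\arcsin\big(k(b+\sin\beta)\big).
\end{equation}
Define
\[
\theta(\beta)=\tfrac12\big(1+\cos\Theta(k_1,\beta)\big).
\]
This is a smooth decreasing function from $[0,\pi/2]$ into $(0,1)$.

Let $\sigma\in(0,b)$, let $\cB=\{\sigma\leq\beta\leq\frac\pi2-\sigma\}\subset\pa\Omega$, and let $N$ be a large integer. Take the union of the part of $\pa\Omega$ below the band $\cB$ and the $N$ teeth
\[
\Big\{q\in\cB:\ \dist\Big(\varphi,\frac{2\pi}{N}\mathbb Z\Big)\leq\frac{\pi}{N}\theta(\beta)\Big\},
\]
and round the corners at a scale which is a small fixed multiple of $1/N$. We obtain a closed disk $\Sigma\subset\pa\Omega$. We orient it by $\gamma$ and put $\Gamma=\pa\Sigma$. Let $n$ be the outward conormal of $\Sigma$. The following properties are immediate, with $C$ depending only on $b$.
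\begin{enumerate}
\item[(G1)] $\Gamma\subset\cB$, and $Y\cdot n\geq0$ on $\Gamma$ because $\theta$ is decreasing.
\item[(G2)] The dilated curve $N\Gamma$ has curvature at most $C$ and reach at least $1/C$.
\item[(G3)] Let $C/N\leq\rho\leq1/C$ and let $q$ lie on the toroidal part. If $\beta(q)\geq\sigma$, then $|B_\rho(q)\cap\pa\Omega\setminus\Sigma|\geq\rho^2/C$. If $\beta(q)\leq\frac\pi2-\sigma$, then $|B_\rho(q)\cap\Sigma|\geq\rho^2/C$.
\item[(G4)] As $N\to\infty$, $\one_\Sigma$ converges weakly$^*$ to the function $\bar\theta$ which equals $\theta$ on $\cB$, $1$ below $\cB$ and $0$ above $\cB$.
\end{enumerate}
As $b\to0$ we have $\theta\to\cos^2\beta$. By (G4) and \eqref{eq:twothirds}, given $\eps>0$ we can fix $b$ so that
\begin{equation}\label{eq:AGamma}
A_\Gamma\leq|\Sigma|<\frac{2\pi}3+\eps\qquad\text{for each $\sigma\in(0,b)$ and all large $N$.}
\end{equation}

\subsection{Minimizers}
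We call $h:\overline\Omega\to[0,1]$ \emph{admissible} if it is Lipschitz, has compact support and satisfies $h\leq1/4$ on $\pa\Omega$. For bounded sets $E\subset\Omega$ of finite perimeter put
\[
\cF_h(E)=P(E;\Omega)+\int_{\pa\Omega}|\one_E-\one_\Sigma|-2\int_Eh .
\]
The first two terms are the mass of the current $T_E=\pa[E]-[\Sigma]$.

\begin{lem}\label{lm:min}
Let $h$ be admissible.
\begin{enumerate}
\item $\cF_h$ has a minimizer. Every minimizer $E$, taken to be open, has trace $\one_\Sigma$ and contains $\Omega\cap\{z<-\cos\sigma\}$. The set $L(E)=\overline{\pa E\cap\Omega}$ is a compact embedded $C^2$ surface with boundary $\Gamma=L(E)\cap\pa\Omega$. Its mean curvature with respect to the normal $\nu$ pointing out of $E$ is $h$. Its outward conormal is $\eta=\cos\alpha\,n+\sin\alpha\,\gamma$, where the angle $\alpha$ of $E$ along $\Gamma$ lies in $(0,\pi)$.
\item If $h\leq h'$ are admissible with minimizers $E$ and $E'$, then $E\cap E'$ minimizes $\cF_h$ and $E\cup E'$ minimizes $\cF_{h'}$.
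\item If admissible functions with uniformly bounded supports converge uniformly to $h$, then their minimizers subconverge to a minimizer of $\cF_h$, and the surfaces converge in $C^1$.
\end{enumerate}
\end{lem}
\begin{proof}
Removing the part of $E$ above a horizontal plane which lies above $\Sigma\cup\spt h$ decreases $\cF_h$, strictly if that part is not null. The same holds for adding $\Omega\cap\{z<-\cos\sigma\}$. So the direct method gives a minimizer, and $\spt T_E\subset\{z\geq-\cos\sigma\}$.

Neither the nearest point projection onto $\overline\Omega$ nor the truncation of multiplicities to $\{0,1\}$ increases the mass of a competitor. Hence $\mathbf M(T_E)\leq\mathbf M(T_E+\pa Q)+2\mathbf M(Q)$ for all compactly supported integral $3$-currents $Q$ in $\R^3$. Therefore, away from $\Gamma$, $T_E$ is an embedded $C^1$ surface with bounded mean curvature. Near a point of $\pa\Omega\setminus\Gamma$ in its support, inward variations would show that its outward mean curvature is at most $h<1/3$ in the weak sense. The strong maximum principle excludes such points.

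A tangent cone of $T_E$ at a point of $\Gamma$ is area minimizing (see \cite{DS93}). It has multiplicity at most one, since it has the form $\pa[F]-[P]$ with $F$ contained in a half-space and $P$ a half-plane in the boundary of that half-space. By Hardt--Simon \cite{HS79} it is a half-plane. Now (V2) and Schauder theory give the regularity, and Hopf's lemma gives $0<\alpha<\pi$.

Statement (2) follows from $\cF_h(E\cap E')+\cF_{h'}(E\cup E')\leq\cF_h(E)+\cF_{h'}(E')$. In (3) the minimum values converge, hence so do the masses, and (V2) applies.
\end{proof}

By (2), to prove uniqueness of a minimizer it suffices to consider nested ones.

\begin{lem}\label{lm:flux}
Let $E^-\subset E^+$ be minimizers of $\cF_h$. Put $D=E^+\setminus E^-$ and $L^\pm=L(E^\pm)$, with angles $\alpha^-\leq\alpha^+$ and conormals $\eta^\pm$. For every smooth vector field $Z$ and every smooth function $\lambda\geq0$,
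\begin{gather}
\int_{L^+}\dv_{L^+}Z-\int_{L^-}\dv_{L^-}Z=2\int_D\dv(hZ)+\int_\Gamma Z\cdot(\eta^+-\eta^-),\label{eq:flux}\\
\int_{L^-}\lambda-\int_{L^+}\lambda\leq\int_D|\nabla\lambda|.\label{eq:weight}
\end{gather}
Moreover $E^-=E^+$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\alpha^+\leq\pi/4$ on $\Gamma$, and $x\cdot\nabla h\geq0$ on $D$;
\item[(b)] $\alpha^-\geq3\pi/4$ on $\Gamma$, and $x\cdot\nabla h\leq-2h$ on $D$.
\end{enumerate}
\end{lem}
\begin{proof}
Identity \eqref{eq:flux} is the first variation formula combined with the divergence theorem on $D$. Comparing $E^-$ with $E^-\cup(D\cap\{\lambda>s\})$ and using $h\geq0$, we get
\[
|L^-\cap\{\lambda>s\}|-|L^+\cap\{\lambda>s\}|\leq\mathcal H^2(D\cap\{\lambda=s\})
\]
for almost every $s>0$. The coarea formula gives \eqref{eq:weight}.

Take $Z=x$ in \eqref{eq:flux}. Since $|L^+|-|L^-|=2\int_Dh$, we obtain
\[
\int_\Gamma x\cdot(\eta^+-\eta^-)=-2\int_D(h+x\cdot\nabla h).
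\]
On $\Gamma$ we have $x\cdot\gamma\geq1$ and $|x\cdot n|\leq b$. So $x\cdot\eta$ is strictly increasing in $\alpha$ on $[0,\pi/4]$ and strictly decreasing on $[3\pi/4,\pi]$. In both (a) and (b) the two sides therefore have opposite signs. It follows that $\alpha^+=\alpha^-$ and $h=0$ on $D$. By Hopf's lemma and the strong maximum principle, the components of $L^+$ and $L^-$ containing $\Gamma$ coincide, as do any two components which meet. Hence $D$ is bounded by closed minimal surfaces, so it is empty.
\end{proof}

\section{Flatness estimates}
In this section we show that a minimizing surface which stays close to $\pa\Omega$ consists of thin strips over the teeth or over the gaps.

Fix $\beta_0\in[0,\pi/2]$ and let $(r_0,z_0)$ be the corresponding parallel. Put
\[
y=(r-r_0)\cos\beta_0+(z-z_0)\sin\beta_0,\qquad a=-(r-r_0)\sin\beta_0+(z-z_0)\cos\beta_0 .
\]
For $\delta<b/4$ let $Q_\delta(\beta_0)=\overline\Omega\cap\{|y|\leq\delta,\ a\leq\delta\}$. On this ring the gradients of $y$ and $a$ are orthonormal, their Hessians are bounded by $C(b)$, and $d\leq a\leq d+y^2$. For $q$ on the parallel $\beta_0$ let $I_q=\{sq:1-\delta/2\leq s\leq1\}\subset Q_\delta(\beta_0)$.

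\begin{theorem}\label{thm:flat}
There is $\kappa\in(0,b)$, depending only on $b$, with the following property. Let $\delta\leq\kappa/4$ and $N\delta\geq1/\kappa$. Let $E$ minimize $\cF_h$ for an admissible $h$, let $L=L(E)$, and let $q$ lie on the parallel $\beta_0$.
\begin{enumerate}
\item Suppose $\beta_0\geq\sigma$ and $\overline E\cap Q_\delta(\beta_0)\subset\{d\leq\kappa\delta\}$. If $q\notin\Sigma$, then $I_q$ misses $L$. If $q\in\Sigma$, then $I_q$ meets $L$ exactly once, at a point where $Nd\leq10^{-2}$ and $|\nu+\gamma(q)|\leq10^{-2}$.
\item Suppose $\beta_0\leq\frac\pi2-\sigma$ and $Q_\delta(\beta_0)\setminus E\subset\{d\leq\kappa\delta\}$. Then the same holds with $\Sigma$ replaced by $\overline{\pa\Omega\setminus\Sigma}$ and $\nu$ by $-\nu$.
\end{enumerate}
\end{theorem}
\begin{proof}
We prove (1) using only local comparisons and $|h|\leq1$. The same argument applied to $\Omega\setminus E$ then proves (2). Suppose (1) fails along a sequence of data with $\kappa\to0$. We suppress the index, write $Q=Q_\delta(\beta_0)$, and pass to subsequences freely.

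\emph{Step 1.} Let $m$ be the maximum of $a$ on $L\cap Q\cap\{y=0\}$, with $m=0$ if this set is empty. We claim that for some $\kappa'\to0$,
\begin{equation}\label{eq:cone}
a\leq m+\kappa'|y|\qquad\text{on }(L\cup E)\cap Q.
\end{equation}
Consider $u=a-\kappa'|y|+C_0y^2$ on $L\cap Q$, where $\kappa'=\kappa+(C_0+1)\delta$. We have $u\leq m$ where $y=0$, and $u\leq0$ on $\Gamma$ and where $|y|=\delta$. Also $L\cap Q$ does not reach $a=\delta$. At any other maximum point, $\nu$ is parallel to $\nabla u=\nabla a+o(1)\nabla y$. So $|\nabla^Ly|^2\geq1/2$ there and $\Delta_Lu\geq C_0-C(b)$. This is impossible if $C_0=C_0(b)$ is large. Hence \eqref{eq:cone} holds on $L\cap Q$. It holds on $E\cap Q$ too, since from a point of that set we reach $L\cap Q$ by increasing $a$.

\emph{Step 2.} We claim that $Nm\to0$. Suppose instead that $Nm\geq c>0$. Dilate by $1/m$ about the point of the parallel under the point where $m$ is attained. Since $\delta/m\to\infty$, $Q$ converges to the half-space $\{a\geq0\}$. The sets $E$ converge to a local perimeter minimizer in $\{a>0\}$. By \eqref{eq:cone} it lies in $\{a\leq1\}$, and its boundary touches the plane $\{a=1\}$. By the strong maximum principle its boundary contains this plane, and near the plane the convergence is in $C^1$.

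Let $C_\rho$ be the solid cylinder of radius $\rho$ and height $2$ around the inner normal at the center of dilation. Each segment in $C_\rho\cap\overline\Omega$ parallel to the axis passes through $E$ and ends outside $E$. As $E$ has trace $\one_\Sigma$, the segment meets $L$ at least twice if it starts outside $\Sigma$. Hence
\[
|L\cap C_\rho|\geq|\Sigma\cap C_\rho|+2|C_\rho\cap\pa\Omega\setminus\Sigma|-o(1).
\]
On the other hand, comparison with $E\setminus C_\rho$ gives
\begin{equation}\label{eq:cut}
|L\cap C_\rho|\leq|\Sigma\cap C_\rho|+\mathcal H^2(\overline E\cap\pa C_\rho\cap\Omega)+o(1),
\end{equation}
and the middle term on the right is at most $4\pi\rho$. By (G3) we get $\rho^2/C\leq2\pi\rho$ for all $\rho\geq C/c$, which is absurd.

\emph{Step 3.} Now dilate by $N$ about $q$. By (G2), $\Sigma$ converges in $C^1$ to a planar domain $\Sigma_\infty$, possibly empty. By \eqref{eq:cone} and Step 2, $L$ and $E$ collapse locally onto the plane, and all points of $L\cap I_q$ tend to the origin. Now \eqref{eq:cut} gives $|L\cap C_\rho|\leq|\Sigma\cap C_\rho|+o(1)$, while the projection of $L$ covers that of $\Sigma$. So $L$ converges to $\Sigma_\infty$ with multiplicity one. By (V2) it is eventually a graph over $\Sigma$ near $q$, with $C^1$ norm tending to zero. Thus the conclusion of (1) holds far enough along the sequence, a contradiction.
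\end{proof}

\section{An auxiliary family of Plateau problems}
In this section we prove the following theorem.

\begin{theorem}\label{thm:family}
If $\sigma$ is small and then $N$ is large, there are admissible functions $h_t$, $t\geq0$, continuous and nondecreasing in $t$, with $h_0=0$ and supports bounded for bounded $t$, such that the following hold.
\begin{enumerate}
\item $\cF_{h_t}$ has a unique minimizer $E_t$. We write $L_t=L(E_t)$.
\item $h_t<1$ on $L_t$, and $\bigcup_tE_t$ is unbounded.
\item $\{sq:0\leq s<1\}\subset E_2\setminus\overline{E_0}$ for every $q\in\Gamma$.
\item If $t\geq2$, $x\in L_t$, $\mu\geq1$ and $\mu x\in\overline\Omega$, then $\mu h_t(\mu x)\leq h_t(x)$.
\item On each bounded set, $h_t$ equals a fixed function $h_\infty$ for large $t$. There is a smooth $\bar h:\R^3\to[0,1]$ with $\bar h\leq h_\infty$ on $\overline\Omega$, with equality where $z\geq-\cos\sigma$. It equals $1$ on $\{r=0,\ z\geq-\cos\sigma\}$ and is at most $1/4$ outside $\Omega$. It vanishes where $z\leq-\cos(\sigma/2)$ and where $\dist(x,\Omega)\geq1/2$.
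\end{enumerate}
\end{theorem}

We treat the ranges $[1,2]$, $[0,1]$ and $[2,\infty)$ in turn. The constants are chosen in the order $b,\kappa,\sigma,\Lambda,N$, where $\Lambda$ is introduced below.

\subsection{The model surfaces}
For $k\leq k_2$ let $M(k,\beta)$ be the closed spherical cap with normal $\xi_k$ bounded by the parallel $\beta$. Let $O(k,\beta)$ be the open convex part of $\Omega$ below it. These sets increase with $k$ and with $\beta$. Let $(k(t),\beta(t))$, $1\leq t\leq2$, run along the polygonal path
\[
(\sigma,\sigma)\longrightarrow(k_1,\sigma)\longrightarrow(k_1,\tfrac\pi2-\sigma)\longrightarrow(k_2,\tfrac\pi2-\sigma),
\]
and write $M_t$ and $O_t$ for the corresponding sets.

Put $\delta_0=\kappa/4$. As $\sigma\to0$, $O_1$ collapses onto the flat disk, and $O_2$ eventually contains any given compact subset of $\Omega\cap B_{1+b}(0)$. Points of $Q_{\delta_0}(\beta_0)$ with $d\geq\kappa\delta_0$ satisfy $a>y^2$, hence $(r-b)^2+z^2<1$, so they lie in this ball. Thus we can fix $\sigma$ so that for all $\beta_0$
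\begin{equation}\label{eq:sigma}
\overline{O_1}\subset\{d\leq\tfrac12\kappa\delta_0\},\qquad Q_{\delta_0}(\beta_0)\cap\{d\geq\kappa\delta_0\}\subset O_2,\qquad \{z\geq0,\ |x|^2\leq1+\tfrac54b\}\subset O_2 .
\end{equation}

By \eqref{eq:angle}, $Y\cdot\xi_k>0$ on $\cB$ for $\sigma\leq k\leq k_2$. Choose a cutoff $0\leq\phi\leq1$, equal to $1$ near $\cB$ and supported in a thin neighborhood of $\cB$ in $\{z<0,\ b<r<1+b\}$ where this inequality persists. The field
\[
Z=\phi Y+(1-\phi)e_3
\]
is tangent to $\pa\Omega$ near $\cB$ and crosses each $M_t$ transversally, out of $O_t$. For some $s_0>0$ independent of $t$, its flow $\Phi_s$ maps $M_t\times[-s_0,s_0]$ diffeomorphically onto a neighborhood of $M_t$ in $\overline\Omega$. Define $\ell_t=-s$ on $\Phi_s(M_t)$ for $|s|\leq s_0$. Put $\ell_t=s_0$ on the rest of $\overline{O_t}$ and $\ell_t=-s_0$ elsewhere in $\overline\Omega$. Then $Z\ell_t=-1$ near $M_t$, and $\ell_t$ is nondecreasing in $t$ because the $O_t$ are nested.

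Choose smooth nondecreasing functions $\chi$ and $\zeta$ with
\begin{gather*}
\chi=0\text{ on }(-\infty,-1],\quad\chi(0)=1,\quad\chi=1+\tfrac b2\text{ on }[1,\infty),\quad\chi'\geq c\chi>0\text{ on }(-1,\tfrac12],\\
\zeta(s)=s\text{ for }s\leq\tfrac12,\qquad\zeta(s)=1\text{ for }s\geq1 .
\end{gather*}
For a large constant $\Lambda>1/s_0$ define
\begin{equation}\label{eq:ht}
h_t=\big(\sigma+(k(t)-\sigma)\zeta(Nd)\big)\,\chi(\Lambda\ell_t),\qquad1\leq t\leq2 .
\end{equation}
These functions are admissible and nondecreasing in $t$, and $h_t\leq1-b/3$.

\begin{lem}\label{lm:limit}
Fix $\Lambda$. Let $N_j\to\infty$ and $t_j\to t$ in $[1,2]$, and let $E_j$ be corresponding minimizers. Then outside any given neighborhood of $M_t\cup\cB$, $E_j$ coincides with $O_t$ for large $j$. On compact subsets of $\Omega$, $L(E_j)$ converges to $M_t$ in $C^2$.
\end{lem}
\begin{proof}
Write $k=k(t)$, $h=k\chi(\Lambda\ell_t)$, and let $\cF_j$ be the $j$-th functional. Put
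\[
\cF_\infty(E)=P(E;\Omega)+\int_{\pa\Omega}\big(\bar\theta+(1-2\bar\theta)\one_E\big)-2\int_Eh .
\]
By (G4), $\cF_j(O_t)\to\cF_\infty(O_t)$. The $E_j$ lie in a bounded set and have bounded perimeters, so a subsequence converges in $L^1$ to a set $E$. For small $s$ let $u_j^s(q)=\one_{E_j}(q-s\gamma(q))$. Counting crossings along normal segments gives
\[
(1+Cs)P(E_j;\Omega\cap\{d<s\})\geq\int_{\pa\Omega}|u_j^s-\one_\Sigma|=\int_{\pa\Omega}\big(\one_\Sigma+(1-2\cdot\one_\Sigma)u^s_j\big).
\]
Along a further subsequence $u_j^s$ converges in $L^1$ for almost every $s$. Let $j\to\infty$ and then $s\to0$, and use the lower semicontinuity of the perimeter in $\{d>s\}$. We obtain $\cF_\infty(E)\leq\liminf\cF_j(E_j)\leq\cF_\infty(O_t)$.

The divergence theorem for $\xi_k$ gives
\[
\cF_\infty(E)\geq\int_{\pa\Omega}\bar\theta+2\int_E(k-h)+\int_{\pa\Omega}(1-2\bar\theta-\xi_k\cdot\gamma)\one_E,
\]
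with equality for $O_t$. The function $1-2\bar\theta-\xi_k\cdot\gamma$ is nonpositive below $\cB$, nonnegative above $\cB$, and equal to $\cos\Theta(k,\beta)-\cos\Theta(k_1,\beta)$ on $\cB$. On each of the three legs of the path it is therefore nonpositive below the parallel $\beta(t)$ and nonnegative above it. Also $k-h<0$ in $O_t$ and $k-h>0$ outside $\overline{O_t}$. Hence $E=O_t$.

Away from $\cB$ the currents $T_{E_j}$ are almost minimizing boundaries, and they converge to $M_t$. So their supports converge locally in the Hausdorff sense, and the convergence is in $C^1$. On compact subsets of $\Omega$ the functions \eqref{eq:ht} are eventually bounded in $C^1$, and Schauder estimates give $C^2$ convergence.
\end{proof}

\subsection{Uniqueness along the comb}

\begin{lem}\label{lm:unique}
If $\Lambda$ is large and then $N$ is large, $\cF_{h_t}$ has a unique minimizer for every $t\in[1,2]$.
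\end{lem}
\begin{proof}
Fix $\Lambda$. Suppose that for some $N_j\to\infty$ and $t_j\to t$ there are minimizers $E^-\subset E^+$ with $|D|>0$, where $D=E^+\setminus E^-$. We drop the index $j$, which is always large, and write $h=h_{t_j}$. Let $\Pi=\{|\Lambda\ell_t|<1/4\}$, a neighborhood of $M_t$ in $\overline\Omega$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:half}
|D\cap\Pi|\geq\tfrac12|D|.
\end{equation}
In this step constants may depend on $\Lambda$ but not on $j$. Choose $\tau>0$ so that the zone $|\beta-\beta(t)|\leq2\tau$ of $\pa\Omega$ lies in $\Pi$. By Lemma \ref{lm:limit} we can apply Theorem \ref{thm:flat} to $E^\pm$ with a fixed small $\delta$: part (1) on the parallels $\beta\geq\beta(t)+\tau$, and part (2) on the parallels $\beta\leq\beta(t)-\tau$. Near these parallels $L^\pm$ are therefore radial graphs $\{(1-v^\pm(q))q\}$ over
\[
\Sigma'=\big(\Sigma\cap\{\beta>\beta(t)+\tau\}\big)\cup\big((\cB\setminus\Sigma)\cap\{\beta<\beta(t)-\tau\}\big),
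\]
with $v^\pm=0$ on $\Gamma$ and $|\nabla v^\pm|\leq C$. Put $w=v^+-v^-$. Let $0\leq\psi(\beta)\leq1$ be smooth, zero for $|\beta-\beta(t)|\leq\tau$ and one for $|\beta-\beta(t)|\geq2\tau$. By Lemma \ref{lm:limit}, with norms taken over $\Sigma'$,
\begin{equation}\label{eq:Dw}
|D\setminus\Pi|\leq C\|\psi^4w\|_1,\qquad\|w\|_1\leq C|D|.
\end{equation}

Subtract the PMC equations of $v^\pm$. We find that $w$ solves a uniformly elliptic linear equation in divergence form. Its coefficients are bounded, except for the zeroth order one, which is $O(N)$ because $|\nabla h|\leq CN$. Testing with $\psi^8w$ gives
\[
\|\nabla(\psi^4w)\|_2^2\leq C\|\psi^3w\|_2^2+CN\|\psi^4w\|_2^2 .
\]
Each parallel meets the interior of $\Sigma'$ in arcs of length at most $C/N$ with endpoints on $\Gamma$. Hence
\begin{equation}\label{eq:poincare}
\|\psi^4w\|_2\leq CN^{-1}\|\nabla(\psi^4w)\|_2,
\end{equation}
and the last term above can be absorbed. By the H\"older and Sobolev inequalities,
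\[
\|\nabla(\psi^4w)\|_2\leq C\|\psi^3w\|_2\leq C\|\psi^4w\|_3^{3/4}\|w\|_1^{1/4}\leq C\|\nabla(\psi^4w)\|_2^{3/4}\|w\|_1^{1/4}.
\]
So $\|\nabla(\psi^4w)\|_2\leq C\|w\|_1$. With \eqref{eq:Dw} and \eqref{eq:poincare} we get $|D\setminus\Pi|\leq C|D|/N$, which proves \eqref{eq:half}.

\emph{Step 2.} In this step constants are independent of both $j$ and $\Lambda$. Write the divergence of $Z$ along the plane $\nu^\perp$ as $\lambda(x)+e(x,\nu)$, where $\lambda=-2z\phi\geq0$. Then $e$ is smooth and vanishes for $x$ near $\cB$.

By Lemma \ref{lm:limit}, the parts of $L^\pm$ where $e\neq0$ lie in vertical graphs $u^\pm$ over a fixed disk. These graphs converge in $C^2$ to a part of $M_t$, and $e$ vanishes near their edges. Differentiate $\int e$ along the graphs of $u^-+s(u^+-u^-)$ and integrate by parts. Since the caps $M_t$ do not depend on $\Lambda$, this yields
\[
\Big|\int_{L^+}e-\int_{L^-}e\Big|\leq C\int|u^+-u^-|\leq C|D|.
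\]
On $\Gamma$ we have $Z\cdot(\eta^+-\eta^-)=(Y\cdot n)(\cos\alpha^+-\cos\alpha^-)\leq0$ by (G1). Therefore \eqref{eq:flux} and \eqref{eq:weight} give
\begin{equation}\label{eq:key}
-\int_D\dv(hZ)\leq C|D|.
\end{equation}

By Lemma \ref{lm:limit}, $Z=Y$ on $D\cap\{Nd\leq1\}$, and there $|Z(Nd)|\leq1$. So \eqref{eq:ht} gives
\[
-\dv(hZ)\geq\sigma\Lambda\chi'(\Lambda\ell_{t_j})-C\qquad\text{on }D.
\]
On $\Pi$ we have $|\Lambda\ell_{t_j}|\leq1/2$, so $\chi'(\Lambda\ell_{t_j})\geq c\chi(-1/2)>0$. Now \eqref{eq:half} and \eqref{eq:key} imply $\Lambda\leq C$. The lemma follows by taking $\Lambda$ larger.
\end{proof}

\subsection{The range $0\leq t\leq1$}
By \eqref{eq:sigma} and Lemma \ref{lm:limit}, Theorem \ref{thm:flat} applies with $\delta=\delta_0$ when $N$ is large. Part (1) applies to $E_1$ for all $\beta_0\geq\sigma$, and part (2) applies to $E_2$ for all $\beta_0\leq\frac\pi2-\sigma$. In particular the angles of $E_1$ and $E_2$ satisfy
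\begin{equation}\label{eq:ends}
\alpha_1\leq\pi/4,\qquad\alpha_2\geq3\pi/4\qquad\text{on }\Gamma .
\end{equation}
For $q\in\Gamma$, the segment $I_q$ meets $L_1$ and $L_2$ only at $q$. The rest of the segment from $0$ to $q$ lies in a fixed compact subset of $O_2\setminus\overline{O_1}$. Hence
\begin{equation}\label{eq:rays}
\{sq:0\leq s<1\}\subset E_2\setminus\overline{E_1}.
\end{equation}

For $0\leq t\leq1$ define $h_t=th_1=t\sigma\chi(\Lambda\ell_1)$. On $M_1$, $\nabla\ell_1$ is a negative multiple of $\xi_\sigma$, and $x\cdot\xi_\sigma<0$. So $x\cdot\nabla h_t\geq0$ everywhere if $\Lambda$ is large. By Lemma \ref{lm:min}(2) every minimizer of $\cF_{h_t}$ is contained in $E_1$. Thus \eqref{eq:ends} and Lemma \ref{lm:flux}(a) give uniqueness, and \eqref{eq:rays} gives property (3) of Theorem \ref{thm:family}.

\subsection{The range $t\geq2$}
Call a set $W\subset\overline\Omega$ \emph{outward stable} if $x\in W$, $\mu\geq1$ and $\mu x\in\overline\Omega$ imply $\mu x\in W$. Let
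\[
W=\{x\in\overline\Omega:\ \Lambda\ell_2\leq\tfrac12\ \text{ or }\ Nd\leq\tfrac12\}.
\]
Since $O_2$ is convex and contains the origin, $x\cdot\nabla\ell_2$ is bounded above by a negative constant near $M_2$. Together with \eqref{eq:xd}, this shows for large $\Lambda$ and $N$ that $W$ is outward stable and that both factors of $h_2$ in \eqref{eq:ht} are nonincreasing along rays from the origin. At each point of $W$ where $h_2>0$, the logarithm of one factor decreases at a rate of order at least $\Lambda$ or $N$. Hence
\begin{equation}\label{eq:h2}
x\cdot\nabla h_2\leq-2h_2\qquad\text{on }W .
\end{equation}
By Lemma \ref{lm:limit} and Theorem \ref{thm:flat}(2), $L_2\subset W$. The set $\Omega\setminus W$ is star-shaped and contains $0\in E_2$, so $\Omega\setminus W\subset E_2$.

We now let a tube grow out of $E_2$. Put $R^2=1+b/2$. Choose a smooth nonincreasing function $\Psi$ and $\eps_0\in(0,b/4)$ with
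\[
\Psi=1\text{ on }(-\infty,1],\quad\Psi=0\text{ on }[1+b,\infty),\quad\Psi(R^2)>\tfrac1R,\quad\Psi'\leq-\tfrac6b\Psi\text{ on }[R^2-\eps_0,\infty).
\]
Choose a smooth convex function $p$, zero on $(-\infty,0]$, with $s_+^2-\eps_0\leq p(s)\leq s_+^2$. For $t\geq2$ let $z_t=(t-3)_+$ and
\[
\varrho_t=r^2+p(z-z_t),\qquad K_t=\{z\geq0,\ r^2+(z-z_t)_+^2<R^2\}.
\]
By \eqref{eq:sigma} there is a smooth function $0\leq\omega\leq1$, equal to $1$ on $\{z\geq0\}\cup\{r=0,\ z\geq-\cos\sigma\}$, such that $\omega\Psi(\varrho_3)$ has compact support in $O_2$. This support contains $\overline{K_3}$, and it misses $W$ when $\Lambda$ and $N$ are large. Define
\[
g_t=\min\{t-2,1\}\,\omega\,\Psi(\varrho_t),\qquad h_t=h_2+(1-h_2)g_t\qquad(t\geq2).
\]
These functions are admissible and nondecreasing in $t$.

At a point of $(W\setminus K_t)\cap\spt g_t$ we have $t>3$, $z>0$ and $\varrho_t\geq R^2-\eps_0>1$. By convexity $x\cdot\nabla\varrho_t\geq\varrho_t$. So on $W\setminus K_t$ we have $g_t<1$ and $x\cdot\nabla g_t\leq-\frac6bg_t$. With \eqref{eq:h2} and $1-h_2\geq b/3$ this gives
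\begin{equation}\label{eq:radial}
h_t<1,\qquad x\cdot\nabla h_t\leq-2(1-g_t)h_2-2g_t=-2h_t\qquad\text{on }W\setminus K_t .
\end{equation}

Let $E$ be any minimizer of $\cF_{h_t}$. Then $E\supset E_2$ by Lemma \ref{lm:min}(2). We claim that $E\supset K_t$. This is clear for $t\leq3$. For $t>3$, the bottom face of $K_t$ lies in $E_2$, and on the rest of $\pa K_t$ the outward normal is $\xi_{1/R}$. The divergence theorem on $K_t\setminus E$ gives
\[
0\leq\cF_{h_t}(E\cup K_t)-\cF_{h_t}(E)\leq2\int_{K_t\setminus E}\Big(\frac1R-h_t\Big).
\]
Since $h_t\geq\Psi(R^2)>1/R$ on $K_t$, the claim follows.

Thus $\overline\Omega\setminus E\subset W\setminus K_t$. By \eqref{eq:ends}, \eqref{eq:radial} and Lemma \ref{lm:flux}(b) the minimizer is unique. This completes property (1). Property (2) follows from \eqref{eq:radial} and $K_t\subset E_t$. The set $W\setminus K_t$ is outward stable because $K_t$ is star-shaped, so \eqref{eq:radial} also gives property (4).

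Finally, $h_\infty=h_2+(1-h_2)\omega\Psi(r^2)$. Near $\pa\Omega$ it equals $h_2$. In the region $z>-\cos(\sigma/2)$, the support of $h_2$ meets $\{Nd\leq1\}$ only near the toroidal part, where $d$ is smooth. There formula \eqref{eq:ht}, with signed $d$, extends smoothly and slightly beyond $\pa\Omega$ with values in $[0,1/4]$. Multiplying this extension by cutoff functions gives $\bar h$ as in property (5). The proof of Theorem \ref{thm:family} is complete.\qed

\section{The main result}
In this section we prove Theorems \ref{thm:A} and \ref{thm:B}. Fix $b$, $\sigma$ and $N$ so that \eqref{eq:AGamma} and Theorem \ref{thm:family} hold.

By Lemma \ref{lm:min} and uniqueness, the sets $E_t$ are nondecreasing and the surfaces $L_t$ depend continuously on $t$ in $C^1$. The minimal surface $L_0$ has no closed component, so every $L_t$ is connected. By the strong maximum principle and Hopf's lemma, two of these surfaces either coincide, or meet only along $\Gamma$ and at a positive angle. Put $E_\infty=\bigcup_tE_t$. Then $E_\infty\setminus E_0$ is the union of the \emph{leaves} $L_t\setminus\Gamma$. Define
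\[
H_*=0\ \text{ on }E_0,\qquad H_*=h_t\ \text{ on }L_t\setminus\Gamma,\qquad H_*=\bar h\ \text{ on }\R^3\setminus E_\infty .
\]
This function is continuous on the open set $E_\infty$ and satisfies $H_*\leq\bar h$, so it is upper semicontinuous. Also $H_*\leq h_t$ on $\overline{E_t}\cap\Omega$. Each leaf meets the axis at a point with $z\geq-\cos\sigma$, and at that point
\begin{equation}\label{eq:strict}
H_*<1=\bar h .
\end{equation}

\begin{lem}\label{lm:slide}
Let either $\cA=\Omega\setminus\overline{E_0}$ and $t=0$, or $\cA=E_t$ and $t\geq2$. Let $V$ be an $h_t$-varifold with $\spt V\subset\Omega\cup\Gamma$. Then $\spt V\subset\mu\cA$ for all $\mu>1$. In particular $\spt V\subset\overline\cA$.
\end{lem}
\begin{proof}
The open set $\cA$ contains the origin, so the inclusion holds for large $\mu$. Suppose $\mu>1$ is the largest value for which it fails. Then $\spt V\subset\mu\overline\cA$, and the contact set $\spt V\cap\mu\,\pa\cA$ is not empty. At a contact point $x$ we have $x/\mu\in\Omega$, so $x\in\mu(L_t\setminus\Gamma)$. Also $x\notin\Gamma$ by Theorem \ref{thm:family}(3).

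In $\overline\Omega$ the mean curvature of $\mu L_t$ is at least $h_t$. This is trivial for $t=0$ and is Theorem \ref{thm:family}(4) otherwise. By (V3) the contact set is open and closed in $\mu L_t$, so it is all of $\mu L_t$. This is impossible, since $\mu\Gamma$ lies outside $\overline\Omega$.
\end{proof}

\subsection{Embedded surfaces}

\begin{pro}\label{pro:embedded}
Let $H\geq0$ be smooth on $\R^3$. Suppose $H\geq H_*$ on $E_\infty$, with strict inequality at some point of every leaf. Then no embedded $H$-surface spans $\Gamma$.
\end{pro}
\begin{proof}
Let $S$ be such a surface, with normal $\nu$. By our choice of orientation, $(S,\nu)$ and $(L_t,\nu)$ induce the same orientation of $\Gamma$. So there is a unique integer valued function $f_t$ with bounded support, locally constant off $S\cup L_t$, which drops by one across $S$ and rises by one across $L_t$ in the direction of their normals. We have $f_t=f_0-\one_{E_t\setminus E_0}$.

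\emph{Step 1.} We claim that $f_0\geq0$. Otherwise let $U$ be the bounded open set where $f_0$ takes its negative minimum. Near a point of $\pa U\setminus L_0$, $U$ is the side of $S$ into which $\nu$ points. So there $\pa U$ has outward mean curvature $-H\leq0$. Comparison with large balls shows that $\overline U$ lies in the convex hull of $L_0$. This is the convex hull of $\Gamma$, so $\overline U\subset\Omega\cup\Gamma$.

Let $\cA=\Omega\setminus\overline{E_0}$. By Lemma \ref{lm:slide}, $L_0\subset\mu\cA$ for all $\mu>1$. We repeat the proof of that lemma with $\overline U$ in place of $\spt V$. All contact points lie on $\pa U\setminus L_0$, where the classical strong maximum principle applies. We conclude that $U\subset\cA$. At a point of $L_0\setminus S$, $f_0$ is larger on the side of $\cA$ than on the other side, so this point is not in $\pa U$. Thus $\pa U\subset S$. This is impossible, because a connected embedded surface with nonempty boundary does not separate $\R^3$.

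\emph{Step 2.} Since $E_\infty$ is unbounded, there is a largest $t$ with $f_t\geq0$. Let $\mathcal C$ be the set of points of $L_t\setminus\Gamma$ which are limits of points of $\Omega\setminus\overline{E_t}$ where $f_t=0$. We claim that $\mathcal C$ is empty.

Let $x\in\mathcal C$. Then $x\in S$, since otherwise $f_t\geq1$ outside $E_t$ near $x$. Near $x$ we have $f_t=c+\one_{S^-}-\one_{E_t}$, where $c$ is an integer and $S^-$ is the side of $S$ out of which $\nu$ points. From $x\in\mathcal C$ we get $c\leq0$, and then $f_t\geq0$ gives $E_t\subset S^-$ near $x$. So $S$ touches $L_t$ from outside, with the same normal. As $H\geq H_*$, the strong maximum principle gives $S=L_t$ and $f_t=0$ near $x$. Thus $\mathcal C$ is open and closed in the leaf. It cannot be the whole leaf, because $H>H_*$ somewhere on it. This proves the claim.

\emph{Step 3.} There are $t_j\downarrow t$ and $x_j\in E_{t_j}\setminus\overline{E_t}$ with $f_{t_j}(x_j)<0$, so that $f_t(x_j)=0$. A subsequence converges to a point $x\in L_t$, and $x\in\Gamma$ by Step 2. Near $x$ use the polar angle $\vartheta$ around $\Gamma$, increasing in the direction of the normals. The surfaces $S$ and $L_s$ are graphs $\vartheta=\vartheta_S$ and $\vartheta=\vartheta_s$ of functions which are continuous up to $\Gamma$ and in $s$. For a suitable branch of $\vartheta_S$,
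\[
f_s=\sum_{i\in\mathbb Z}\big(\one_{\{\vartheta+2\pi i<\vartheta_S\}}-\one_{\{\vartheta+2\pi i<\vartheta_s\}}\big).
\]
So $f_t\geq0$ gives $\vartheta_S\geq\vartheta_t$, and $f_{t_j}(x_j)<0$ gives equality at $x$. Hence $S$ lies on the outer side of $L_t$ and is tangent to it at $x$. By Hopf's lemma they coincide near $x$, and $f_t=0$ there. This contradicts Step 2.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:B}]
We have $H_*<1$ on $E_\infty$. So Proposition \ref{pro:embedded} applies to every constant $H\geq1$.
\end{proof}

\subsection{Arbitrary surfaces}
Let $\mathcal G$ be the class of upper semicontinuous functions $G$ with $H_*\leq G\leq\bar h$ and $G=H_*$ outside a bounded set. On a given bounded set we have $H_*=\bar h$ outside $E_\tau$ when $\tau$ is large, by Theorem \ref{thm:family}(5). Hence
\begin{equation}\label{eq:tau}
G=H_*\quad\text{outside }E_\tau
\end{equation}
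for some $\tau$ depending only on that bounded set.

\begin{lem}\label{lm:rigid}
Let $G\in\mathcal G$ satisfy \eqref{eq:tau} and let $V$ be a $G$-varifold. Then $\spt V\subset\Omega\cup\Gamma$, and $\spt V\subset\Omega$ if $V$ is closed. If $\spt V\not\subset\overline{E_\tau}$, then $V$ is spanning and $V=L_t+V'$ for some $t$, where $V'$ is zero or a closed $G$-varifold.
\end{lem}
\begin{proof}
By (V3) applied to large balls, $\spt V\subset\{z\geq-\cos(\sigma/2)\}$. Suppose the signed distance from $\Omega$ attains a maximum $s\geq0$ on $\spt V$ at $x$. Then $x$ lies over the toroidal or the cylindrical part. So near $x$, $\spt V$ lies in a smooth domain whose boundary passes through $x$ with mean curvature at least $\frac1{2(1+b+s)}>\bar h(x)$. By (V3), $V$ is spanning and $x\in\Gamma$. This proves the first statement.

For large $t$ we have $G\leq h_t$ on $\spt V$, so $\spt V\subset\overline{E_t}$ by Lemma \ref{lm:slide}. If $V$ is spanning, Lemma \ref{lm:wedge} now shows that near $\Gamma$ it is a single $C^{1,1/2}$ sheet with boundary $\Gamma$.

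Suppose $\spt V\not\subset\overline{E_\tau}$ and let $t>\tau$ be the least value with $\spt V\subset\overline{E_t}$. By the $C^1$ continuity of the leaves, either $\spt V$ meets $L_t\setminus\Gamma$, or $V$ is spanning and its sheet is tangent to $L_t$ at a point of $\Gamma$. Since $L_t\neq L_\tau$, near any such point $\spt V$ lies outside $E_\tau$. So there $G=H_*\leq h_t$ on $\spt V\setminus\Gamma$. In the second case Hopf's lemma produces an interior contact point. Then (V3) and connectedness give $L_t\subset\spt V$. In particular $\Gamma\subset\spt V$, so $V$ is not closed.

The varifold $V'=V-L_t$ is nonnegative and vanishes near $\Gamma$. By (V4) its generalized mean curvature is that of $V$. So it is zero or a closed $G$-varifold.
\end{proof}

\begin{Def}
We call $G\in\mathcal G$ \emph{tame} if there is no closed $G$-varifold, and every spanning $G$-varifold is an embedded $C^{1,1/2}$ surface with boundary $\Gamma$ and multiplicity one.
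\end{Def}

\begin{lem}\label{lm:tame}
\begin{enumerate}
\item $H_*$ is tame.
\item Suppose $G_i\in\mathcal G$ decrease pointwise to a tame function $G$, and all $G_i$ equal $H_*$ outside one bounded set. Then $G_i$ is tame for large $i$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Apply Lemma \ref{lm:rigid} with $\tau=0$. A closed $H_*$-varifold would lie in $\overline{E_0}\cap\Omega$, where $H_*=0$. It would be stationary with compact support, which is impossible. Hence a spanning $H_*$-varifold $V$ either equals some $L_t$ or lies in $\overline{E_0}$. In the latter case it is a $0$-varifold, and Lemma \ref{lm:slide} gives $\spt V\subset L_0$. Then $V=L_0$ by the constancy theorem and Lemma \ref{lm:wedge}.

(2) One value of $\tau$ works in \eqref{eq:tau} for all $G_i$. By upper semicontinuity and monotone convergence, a limit of $G_i$-varifolds satisfies the corresponding first variation inequality for $G$.

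Suppose there are closed $G_i$-varifolds for infinitely many $i$. By Lemma \ref{lm:rigid} they lie in the compact set $\overline{E_\tau}$. After normalizing their masses to one, we obtain a closed $G$-varifold in the limit, a contradiction.

Now suppose that for infinitely many $i$ there is a spanning $G_i$-varifold $V_i$ which is not an embedded surface. By Lemma \ref{lm:rigid} and the previous paragraph, $\spt V_i\subset\overline{E_\tau}$ for large $i$. If the masses were unbounded, normalizing them would again give a closed $G$-varifold. So by (V1) a subsequence converges to a spanning $G$-varifold. This limit is an embedded surface of multiplicity one. By (V2) so is $V_i$ for large $i$ in the subsequence, a contradiction.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:A}]
The function $\bar h-H_*$ is nonnegative and lower semicontinuous. So it is the increasing limit of smooth functions $u_i$ with $0\leq u_i\leq(1-\frac1i)(\bar h-H_*)$. Put $H_i=\bar h-u_i$. Then $H_i$ is smooth, $H_i\leq\bar h$, $H_i\downarrow H_*$, and $H_i>H_*$ wherever $H_*<\bar h$.

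Let $\{\psi_j\}_{j\geq1}$ be a locally finite smooth partition of unity on $\R^3$ with compact supports. We choose indices $i_1,i_2,\dots$ so that all the functions
\[
G_m=\sum_{j\leq m}\psi_jH_{i_j}+\Big(1-\sum_{j\leq m}\psi_j\Big)H_*\in\mathcal G
\]
are tame. This is possible by Lemma \ref{lm:tame}. Indeed $G_0=H_*$, and once $i_1,\dots,i_{m-1}$ are fixed, $G_m$ decreases to $G_{m-1}$ as $i_m\to\infty$. Define
\[
H=\sum_{j\geq1}\psi_jH_{i_j}.
\]
Then $H$ is smooth and $0\leq H_*\leq H\leq1$. By \eqref{eq:strict}, $H>H_*$ at some point of every leaf. On each compact set $H=G_m$ for large $m$. Hence there is no closed $H$-varifold, and every spanning $H$-varifold is an embedded surface of multiplicity one.

Suppose $X$ is an $H$-surface spanning $\Gamma$. Its varifold is then a connected embedded surface $S$ with boundary $\Gamma$ and multiplicity one. By the constancy theorem the current $X_\#[\cM]$ orients $S$, and its boundary is the oriented curve $\Gamma$. By \eqref{eq:H}, $S$ has weak mean curvature $H$ with respect to the corresponding normal $\nu$. So $S$ is smooth up to the boundary and is an embedded $H$-surface spanning $\Gamma$. This contradicts Proposition \ref{pro:embedded}.

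Together with \eqref{eq:AGamma} this proves the first statement. If $c^2>2/3$, then the pair $(\Gamma,H)$ satisfies \eqref{eq:area} when $\eps$ is small. So no constant larger than Steffen's $\sqrt{2/3}$ guarantees existence.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD05} G. Alberti and A. DeSimone, \emph{Wetting of rough surfaces: a homogenization approach}, Proc. R. Soc. A 461 (2005), 79--97.
\bibitem{All72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem{All75} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975), 418--446.
\bibitem{BCG02} F. Bethuel, P. Caldiroli and M. Guida, \emph{Parametric surfaces with prescribed mean curvature}, Rend. Sem. Mat. Univ. Politec. Torino 60 (2002), 175--231.
\bibitem{CM07} L. A. Caffarelli and A. Mellet, \emph{Capillary drops: contact angle hysteresis and sticking drops}, Calc. Var. Partial Differential Equations 29 (2007), 141--160.
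\bibitem{DHT10} U. Dierkes, S. Hildebrandt and A. J. Tromba, \emph{Regularity of minimal surfaces}, Springer, 2010.
\bibitem{DSc15} F. Duzaar and C. Scheven, \emph{The evolution of $H$-surfaces with a Plateau boundary condition}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015), 109--157.
\bibitem{DS93} F. Duzaar and K. Steffen, \emph{Boundary regularity for minimizing currents with prescribed mean curvature}, Calc. Var. Partial Differential Equations 1 (1993), 355--406.
\bibitem{DS99} F. Duzaar and K. Steffen, \emph{Parametric surfaces of least $H$-energy in a Riemannian manifold}, Math. Ann. 314 (1999), 197--244.
\bibitem{GS72} R. Gulliver and J. Spruck, \emph{Existence theorems for parametric surfaces of prescribed mean curvature}, Indiana Univ. Math. J. 22 (1972), 445--472.
\bibitem{HS79} R. Hardt and L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979), 439--486.
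\bibitem{Hei69} E. Heinz, \emph{On the nonexistence of a surface of constant mean curvature with finite area and prescribed rectifiable boundary}, Arch. Rational Mech. Anal. 35 (1969), 249--252.
\bibitem{Hil70} S. Hildebrandt, \emph{On the Plateau problem for surfaces of constant mean curvature}, Comm. Pure Appl. Math. 23 (1970), 97--114.
\bibitem{Lop25} R. L\'opez, \emph{Open problems on compact constant mean curvature surfaces with boundary}, arXiv:2505.01143.
\bibitem{Mag12} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem{Sch09} R. Sch\"atzle, \emph{Lower semicontinuity of the Willmore functional for currents}, J. Differential Geom. 81 (2009), 437--456.
\bibitem{SW89} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989), 683--691.
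\bibitem{Ste72} K. Steffen, \emph{Ein verbesserter Existenzsatz f\"ur Fl\"achen konstanter mittlerer Kr\"ummung}, Manuscripta Math. 6 (1972), 105--139.
\bibitem{Ste76a} K. Steffen, \emph{Isoperimetric inequalities and the problem of Plateau}, Math. Ann. 222 (1976), 97--144.
\bibitem{Ste76b} K. Steffen, \emph{On the existence of surfaces with prescribed mean curvature and boundary}, Math. Z. 146 (1976), 113--135.
\bibitem{Str88} M. Struwe, \emph{Plateau's problem and the calculus of variations}, Princeton University Press, 1988.
\bibitem{WX19} G. Wang and C. Xia, \emph{Uniqueness of stable capillary hypersurfaces in a ball}, Math. Ann. 374 (2019), 1845--1882.
\bibitem{Wen69} H. C. Wente, \emph{An existence theorem for surfaces of constant mean curvature}, J. Math. Anal. Appl. 26 (1969), 318--344.
\bibitem{Wh09a} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009), 41--62.
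\bibitem{Wh09b} B. White, \emph{Which ambient spaces admit isoperimetric inequalities for submanifolds?}, J. Differential Geom. 83 (2009), 213--228.
\bibitem{Wh10} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010), 421--432.
\bibitem{Wh21} B. White, \emph{Mean curvature flow with boundary}, Ars Inven. Anal. (2021).
\bibitem{Zhou22} H. Zhou, \emph{A blow-up method to prescribed mean curvature graphs with fixed boundaries}, arXiv:2208.07213.
\end{thebibliography}

\end{document}
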